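\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title{Julia Sets and Kleinian Groups with Circle Packing Limit Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Limit sets of Kleinian groups and Julia sets of rational maps can look very much alike. For instance, the limit set of the reflection group of any polyhedral circle packing is homeomorphic to a Julia set \cite{LLM}. It was nevertheless conjectured (see \cite{LLMM,LZ}) that no quasiconformal homeomorphism of the sphere carries a connected Julia set onto a limit set, apart from Jordan curves and the whole sphere. Luo, Mj and Mukherjee \cite{LMM} recently disproved this: the Julia set of $z^2-3/4$ is quasiconformally equivalent to limit sets of groups on a Bers boundary. The quotient manifolds in their examples contain essential annuli. In this paper we prove the conjecture for all geometrically finite acylindrical groups.

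We call a limit set a {\it circle packing} if the components of its complement are round discs, at least three in number. The discs may be tangent.

\head{Theorem I.} {\sl Let $\Lambda$ be the limit set of a geometrically finite Kleinian group. If $\Lambda$ is a circle packing, then no quasiconformal homeomorphism of the sphere carries the Julia set of a rational map onto $\Lambda$.}

\medskip
By work of Thurston and McMullen \cite{McM}, a geometrically finite acylindrical group of infinite covolume is quasiconformally conjugate to one whose limit set is a circle packing. So theorem I applies to all these groups. By \cite{KMS} it also applies to every maximally parabolic group with more than two components. No assumption is made on the rational map.

Two cases of theorem I were known. Bonk, Lyubich and Merenkov \cite{BLM} treated convex cocompact groups and postcritically finite maps, where both sets are Sierpi\'nski carpets; Merenkov \cite{Mer} has a local version. For packings with tangencies the closest result is that of Luo and Zhang \cite{LZ}. They consider gaskets, that is, packings with connected contact graph. They show that the contact graph of a counterexample must be bipartite, which excludes the Apollonian gasket, and they exclude quadratic maps. As far as we know, bipartite packings and maps of higher degree had not been dealt with.

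The proof rests on two further results, stated loosely here and in full in sections 2 and 5.

\head{Theorem II.} {\sl A local quasiconformal symmetry of $\Lambda$ is piecewise M\"obius on $\Lambda$. It can change from one M\"obius map to another only at points of tangency.}

\head{Theorem III.} {\sl Suppose that a component of the contact graph is bipartite and edge transitive, and has a piecewise M\"obius symmetry which is not M\"obius. Then it contains a $4$-cycle on which every such symmetry is injective.}

\medskip
One step of our proof resembles an argument of Keen, Maskit and Series \cite{KMS}. There an Euler characteristic count forces three parabolics to have product one. Such elements generate a rigid triply punctured sphere group, and a comparison of areas identifies the component subgroup containing it. Here such elements arise from a map instead of a group. A rational map as in theorem I would be piecewise M\"obius on $\Lambda$, and the places where it changes form a planar graph. Euler's formula gives this graph a trivalent vertex, which is again a triple of parabolics with product one. The resulting rigidity yields theorem III. On the other hand, the iterates of the map must crush every cycle to a single edge.

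That last fact, like lemma 3.1 below, is due for gaskets to Luo and Zhang \cite{LZ}; we include proofs. The rescaling argument for theorem II is in the spirit of \cite{BKM,BLM}.

Section 1 contains notation and some facts about relations among parabolics. Theorem II is proved in section 2. In section 3 we study the dynamics of a hypothetical rational map. In section 4 we cut the contact graph along $4$-cycles, and in section 5 we prove theorems III and I.

\section{Preliminaries}

\head{1.1. Circle packings.}
Throughout, $\Lambda$ is as in theorem I. A {\it disc} is a component of its complement, and a {\it circle} is the boundary of a disc. A point where two discs are tangent is a {\it contact point}. Near it, the complement of the two discs consists of two {\it horns}.

The set $\Lambda$ is connected and has zero area, and each of its points is a limit of discs whose diameters tend to zero. An element of $PSL(2,{\bf C})$ is determined by the images of any three discs.

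Let $\Gamma$ be the group of all elements of $PSL(2,{\bf C})$ preserving $\Lambda$. It is discrete and contains the given group with finite index, so it is geometrically finite. We use the following standard facts (see \cite{Maskit}).
\begin{itemize}
\item Every point of $\Lambda$ is conical or parabolic. The parabolic points of rank 1 are the contact points. Those of rank 2 lie on no circle.
\item The stabiliser $\Gamma_v$ of a disc $v$ is a Fuchsian lattice whose cusps are the contact points on $\partial v$.
\item Let $H$ be the convex hull of $\Lambda$; it is bounded by the planes over the circles. There is an invariant family of disjoint horoballs at the parabolic points, each meeting only those boundary planes which pass through its base point, whose complement $H_0$ in $H$ has compact quotient.
\end{itemize}
We also need the theorem of Bonk, Kleiner and Merenkov \cite{BKM} that a quasisymmetric map between two circle packings, the first of zero area, is the restriction of a M\"obius map. In particular, a quasiconformal homeomorphism of the sphere preserving $\Lambda$ agrees on $\Lambda$ with an element of $\Gamma$.

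\head{1.2. The contact graph.}
This graph has a vertex for each disc and an edge for each contact point. It has no loops or multiple edges. We draw it on the sphere by joining a point in each disc to the contact points on its circle, and we identify a neighbour of $v$ with the corresponding point of $\partial v$. The components of the graph are called {\it clusters}.

A cluster with at least one edge is {\it homogeneous} if it is bipartite and the subgroup $\Gamma_0\subset\Gamma$ preserving the cluster and each of its two colours is transitive on its edges. In that case each $\Gamma_v$ has exactly one cusp.

\head{1.3. Relations among parabolics.}
Fix a disc $v$. For a neighbour $x$, let $P_x$ be the generator of the stabiliser of $x$ in $\Gamma_v$ which moves $\partial v$ in the positive direction, lifted to have trace 2. If $v$ is the upper half plane, $P_x$ subtracts a constant $\kappa_x>0$ from $1/(z-x)$, and
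$$\tr P_x^iP_y^j=2-ij\,\lambda(x,y),\qquad \lambda(x,y)=\kappa_x\kappa_y(x-y)^2 .$$
The numbers $\sqrt\lambda$ are Penner's lambda lengths \cite{Pen}, and they satisfy Ptolemy's identity. A cusp $z$ in a given arc of $\partial v-\{x,y\}$ is determined by $\lambda(z,x)$ and $\lambda(z,y)$.

In a homogeneous cluster, $\lambda(x,y)$ depends only on the discs $x,y$ and not on their common neighbour $v$. Indeed, any other common neighbour is the image of $v$ under a M\"obius map preserving $x$ and $y$. This map matches the parabolics at the contact points, because all edges are equivalent.

\head{Lemma 1.1.} {\sl Let $x_1,\dots,x_m$, $m\ge1$, be distinct cusps of $\Gamma_v$ in cyclic order, and suppose that $P_{x_1}^{j_1}\cdots P_{x_m}^{j_m}=1$ in $\Gamma_v$ with all $j_i\neq0$. Write $\lambda_{il}=\lambda(x_i,x_l)$. Then $m\ge3$, and the following hold.

(i) If $m=3$, the $j_i$ are equal if and only if the $\lambda_{il}$ are equal. The common value of the $j_i$ is then determined by that of the $\lambda_{il}$.

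(ii) If $m=3$ and $\Gamma_v$ has one cusp, it is a triangle group of signature $(2,3,\infty)$, $(3,3,\infty)$ or $(2,4,\infty)$.

(iii) If $m=4$, the $j_i$ are equal and $\lambda_{12}=\lambda_{23}=\lambda_{34}$, then $\lambda_{41}=\lambda_{12}$.}

\head{Proof.} Clearly $m\geq3$. If $m=3$, the product of two of the factors is parabolic, so $j_ij_l\lambda_{il}=4$ for $i\ne l$. This gives (i), except for the sign of the common value $j$. If $j$ and $-j$ both gave relations, then $P_{x_1}^j$ and $P_{x_2}^j$ would commute, which is false.

For (ii), the three factors generate a triply punctured sphere group, as in \cite{KMS}. It has area $2\pi$, and its index $n$ is at least 3 since it has three cusps. So $\Gamma_v$ has area at most $2\pi/3$, and hence signature $(p,q,\infty)$ with $1-1/p-1/q=1/n$. The subgroup is torsion free, so $p$ and $q$ divide $n$. Only the three listed signatures remain.

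For (iii), let the product of the lifts be $\epsilon I$, and put $t_{il}=2-j^2\lambda_{il}$. Then $t_{12}=\epsilon t_{34}$ and $t_{23}=\epsilon t_{41}$. If $\epsilon=1$ we are done. If $\epsilon=-1$, all four traces vanish. \qed

We call the three groups in (ii) {\it small}. The quotient of a small group is a punctured sphere with two cone points, and it carries only one simple geodesic from the cusp to itself. This proves the next lemma.

\head{Lemma 1.2.} {\sl If $\Gamma_v$ is small, there is only one non-empty invariant family of pairwise non-crossing geodesics joining cusps. It cuts $v$ into ideal squares in the case $(2,4,\infty)$, and into ideal triangles otherwise. Each of these polygons is preserved by a rotation in $\Gamma_v$ which permutes its vertices cyclically. Their sides all have the same $\lambda$, and their corners form at most two orbits.}

\medskip
By Ptolemy's identity, a diagonal of one of the squares has twice the $\lambda$ of a side.

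\section{Local symmetries}

\head{Theorem II.} {\sl Let $f$ be a non-constant quasiregular map on a neighbourhood $U$ of $\xi\in\Lambda$, with $f^{-1}(\Lambda)=U\cap\Lambda$. Suppose that $f$ is injective near $\xi$, or that $\xi$ is parabolic of rank 2. If $\xi$ is not a contact point, then near $\xi$ the map $f$ agrees on $\Lambda$ with an element of $\Gamma$. If $\xi$ is a contact point, this holds in each horn separately.}

\head{Proof.} Take $U$ round. If a disc $D$ meets $U$, then $f(D\cap U)$ lies in a single disc $f_*D$. Fix $r$ so that every point of $H_0$ is within $r-1$ of at least three boundary planes. Let ${\cal D}(x)$ be the finite set of discs whose planes are within $r$ of $x$. We claim that, for $x\in H_0$ close enough to $\xi$, there is $\gamma_x\in\Gamma$ with $f_*D=\gamma_xD$ for all $D\in{\cal D}(x)$.

It is enough to prove this along a subsequence of any sequence $x_n\to\xi$ in $H_0$. Choose $\alpha_n\in\Gamma$ with $\alpha_n^{-1}x_n$ bounded. We may assume that $\alpha_n\to\xi$ locally uniformly off a point $p$. On each compact set avoiding $p$, the map $f\alpha_n$ is eventually injective. This needs comment only when $\xi$ has rank 2. In that case put $\xi=\infty$. The compact set is sent by $\alpha_n$ to sets of bounded Euclidean diameter tending to $\infty$. Near $\xi$, the map $f$ is a power map in quasiconformal coordinates, so it is injective on these sets.

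Choose $\beta_n\in PSL(2,{\bf C})$ so that $h_n=\beta_nf\alpha_n$ fixes three given points other than $p$. A subsequence converges, off $p$, to a quasiconformal homeomorphism $h$ of the sphere. Take three discs whose closures avoid $p$. Their images under $h_n$ are distinct discs of $\beta_n\Lambda$, with diameters bounded below. So, for a fixed base point $o$, the point $\beta_n^{-1}o$ is at bounded distance from three boundary planes of $H$, and therefore from $H_0$. After a bounded correction we may thus assume that $\beta_n\in\Gamma$.

Now $h^{-1}(\Lambda)=\Lambda$, so $h$ agrees on $\Lambda$ with some $\gamma\in\Gamma$. For each disc $D$ we get $\beta_nf_*(\alpha_nD)=\gamma D$ when $n$ is large. Only finitely many $D$ occur in the sets ${\cal D}(\alpha_n^{-1}x_n)$, so the claim holds with $\gamma_{x_n}=\beta_n^{-1}\gamma\alpha_n^{-1}$.

The element $\gamma_x$ is unique, and $\gamma_x=\gamma_y$ if $d(x,y)\le1$. Hence it is constant along paths in $H_0$ which stay close to $\xi$. Let $D,D'$ be small discs near $\xi$, in the same horn if $\xi$ is a contact point. Join points of $H_0$ on their planes by a geodesic, and replace each passage through a horoball by a path in the intersection of its boundary with $H$. This intersection is a strip or a plane. The horoballs met are small, except possibly one based at $\xi$. For that one, the entry and exit points lie far out in the same end of the strip or plane, and we join them there. The resulting path stays close to $\xi$.

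So a single element of $\Gamma$ agrees with $f_*$ on all these discs. By continuity it agrees with $f$ on $\Lambda$. \qed

A contact point at which the two horns carry different elements is a {\it break}. Suppose that, as we pass a break $x$ in the positive direction along $\partial v$, the element changes from $\gamma$ to $\gamma'$. Then $\gamma'=\gamma P_x^j$ for an integer $j\ne0$, the {\it jump}. The other disc at $x$ gives the same $j$, since both the direction and the generator are reversed. If a circle has finitely many breaks, then going once around it gives a relation as in lemma 1.1.

\head{Lemma 2.1.} {\sl If a circle has a break, it has at least three. If the map is injective on that circle, it has at least four.}

\head{Proof.} The first statement is contained in lemma 1.1. If there are three breaks and the map is injective, compose it with a M\"obius map so that it preserves the circle and fixes the breaks. It is $C^1$, and its derivatives at the two ends of each arc are reciprocal. Since three is odd, they all equal 1. So each piece is the identity, a contradiction. \qed

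\head{Definition 2.2.} A {\it piecewise symmetry} of a homogeneous cluster is a map on the union of its circles, continuous on each circle, with the following properties. Finitely many contact points cut the circles into pieces, on each of which the map agrees with an element of $\Gamma_0$. In each horn of each contact point, the two circles carry the same element.

\medskip
A piecewise symmetry induces a map of the cluster to itself, and breaks and jumps are defined as above. If one side of a cycle contains no break, the map agrees with a single element on all the circles and arcs in that side. That element agrees with the map on the vertices of the cycle.

\section{Dynamics on the contact graph}

In this section we suppose that theorem I fails. Conjugating the rational map, we obtain a quasiregular map $F$ of the sphere, of degree at least two, with $F^{-1}(\Lambda)=\Lambda$. The discs correspond to the Fatou components. By Sullivan's theorem \cite{Sul}, each is eventually periodic.

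\head{Lemma 3.1.} {\sl No critical point of $F$ lies on a circle.}

\head{Proof.} Let $c$ be such a point, of local degree $m$. Each disc at $F(c)$ has $m$ local preimages at $c$, lying in different discs. So $m=2$, the point $c$ is a contact point, and both discs at $c$ map to the same disc $D$. For all small $t$, the complement of $D$ contains a ball of radius comparable to $t$ within distance $t$ of $F(c)$. This property survives pulling back by quasiconformal maps and by $z^2$. But it fails for the complement of two tangent discs at their contact point. \qed

By theorem II, $F$ therefore maps edges to edges, and each circle has finitely many breaks.

\head{Proposition 3.2.} {\sl Every finite connected subgraph with at least one edge is mapped onto a single edge by some iterate of $F$. Every cluster with an edge is homogeneous.}

\head{Proof.} Let $e$ be a periodic edge at a disc $v$, and replace $F$ by an iterate fixing $e$ and both its discs. Put $e$ at $\infty$. In each horn, $F$ is a translation along the strip. This translation is not trivial, because $F$ has finitely many fixed points. It does not move points towards $e$, because no disc wanders. Hence there is a backward orbit on $\partial v$ whose $n$th point is at spherical distance comparable to $1/n$ from $e$.

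A quasiconformal map of $v$ onto the unit disc conjugates $F$ to a finite Blaschke product. This conjugacy and its inverse are H\"older continuous up to the boundary. So $e$ corresponds to a boundary fixed point which is not repelling, and this must be the Denjoy--Wolff point. That point is unique, so each disc lies on at most one periodic edge.

Every edge is eventually periodic, since its endpoints are. Hence any two edges with a common vertex have the same image under some iterate. The first statement follows, and it shows that there are no odd cycles.

Let $e,e'$ be edges of one cluster, and let $F^n$ map a path containing them onto one edge. Let $\gamma,\gamma'\in\Gamma$ agree with $F^n$ in a horn at $e$ and at $e'$ respectively. Then $\gamma'^{-1}\gamma$ takes $e$ to $e'$ and preserves colours. \qed

\head{Proposition 3.3.} {\sl No critical point of $F$ lies in $\Lambda$.}

\head{Proof.} Let $c\in\Lambda$ have local degree $m\ge2$. Then $F$ is not injective on $\Lambda$ near $c$, so by theorem II the point $c$ is not parabolic of rank 2. By lemma 3.1, it is conical and lies on no circle. Nor does $F(c)$ lie on a circle.

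\smallskip
{\it The breaks near $c$ are periodic.} By theorem II, the local deck transformation of $F$ at $c$ agrees on $\Lambda$ with an elliptic $\rho\in\Gamma$ of order $m$. Since $c$ is a conical endpoint of the axis of $\rho$, there is a loxodromic $\tau\in\Gamma$ with the same axis, attracting at $c$. It commutes with $\rho$, so the equation $\tau'F=F\tau$ defines a map $\tau'$ on $\Lambda$ near $F(c)$.

Extend $\tau'$ over each small disc by one of the branches of $F\tau F^{-1}$. The result is a homeomorphism, uniformly quasiconformal on the discs. Near any point other than $F(c)$, it agrees on $\Lambda$ with a quasiconformal map. By Rickman's lemma \cite{Rick}, such a homeomorphism is quasiconformal. So by theorem II we may take $\tau'\in\Gamma$. It follows that, near $c$, an edge $e$ is a break if and only if $\tau e$ is.

\smallskip
{\it They form a square grid.} There are breaks arbitrarily near $c$. To see this, take a small $\rho$-invariant round loop about $c$. Its intersection with $\Lambda$, together with the circles of the discs it meets, is a connected $\rho$-invariant set. If this set had no breaks, $F$ would agree on it with one M\"obius map. This is impossible because $F\rho=F$ there.

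Let $B$ be the $\tau$-invariant graph which coincides near $c$ with the graph of breaks. It lies in the annulus $A$ complementary to the fixed points of $\tau$, and gives a finite graph on the torus $A/\langle\tau\rangle$, with $V$ vertices and $E$ edges. The map $F$ is injective on small circles near $c$, so lemma 2.1 gives $V\le E/2$. The contact graph is bipartite, so at most $E/2$ faces are simply connected. By Euler's formula, both bounds are equalities. Thus all vertices have degree 4 and all faces are quadrilaterals, and $B$ lifts to the square grid in the universal cover of $A$.

\smallskip
{\it The contradiction.} A cycle near $c$ which surrounds $c$ is mapped to a closed path winding $m$ times about $F(c)$. Each simple cycle has length at least 4, so this path has length at least $4m\ge8$. By $\tau$-invariance, every $4$-cycle of the contact graph therefore lifts to the universal cover of $A$. In the square grid, two opposite corners of a square lie together on no other square and have no further common neighbour. It follows that every $4$-cycle lies in one closed face of $B$.

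Let $v$ be a vertex of $B$ near $c$, with breaks $x_1,\dots,x_4$ in order. Call two neighbours of $v$ {\it linked} if they lie with $v$ on a $4$-cycle. We have just shown that linked neighbours lie in a common closed arc $[x_i,x_{i+1}]$.

On the face between $x_i$ and $x_{i+1}$, the map $F$ agrees with some $\gamma_i\in\Gamma$. Put $y_i=\gamma_1^{-1}F(x_i)$. Then $y_1=x_1$ and $y_2=x_2$, the $y_i$ are in cyclic order, and consecutive ones are linked. Hence $y_3\in(x_2,x_3]$ and $y_4\in[x_4,x_1)$. Since $y_3$ and $y_4$ are linked, $y_3=x_3$. So $\gamma_1$ and $\gamma_2$ agree on the three discs $v,x_2,x_3$, and are equal. But $x_2$ is a break. \qed

\section{Walls and blocks}

In this section we fix a homogeneous cluster containing a $4$-cycle. A {\it side} of a cycle is one of its two open complementary regions. For vertices $x,y$ of the same colour, let $N(x,y)$ be the set of their common neighbours. It is finite, because $x$ and $y$ have disjoint closures. Let $K(x,y)$ be the graph joining $x$ and $y$ to $N(x,y)$.

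One $4$-cycle {\it crosses} another if it has vertices in both of its sides. The two cycles then share a pair of opposite vertices $x,y$, and their other vertices alternate in $N(x,y)$.

\head{Definition 4.1.} A {\it wall} is a $4$-cycle crossed by no other.

\medskip
If $|N(x,y)|\geq3$, the boundary of each face of $K(x,y)$ is a wall. Indeed, the face contains no common neighbour of $x$ and $y$. The other side is divided by a path from $x$ to $y$, so it contains no common neighbour of the other two vertices. In particular walls exist, and by homogeneity every edge lies on one.

A wall through $v$ determines a {\it chord} of $v$, namely the geodesic joining its two contact points on $\partial v$. The chords form a non-crossing $\Gamma_v$-invariant family, so they fall into finitely many orbits. Each chord comes from finitely many walls. The regions into which the chords cut $v$ are its {\it tiles}. If $\Gamma_v$ is small, they are described by lemma 1.2.

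\head{Lemma 4.2.} {\sl There is no infinite strictly decreasing sequence of sides of walls all containing a given edge.}

\head{Proof.} Such sides would all contain some vertex. Join it by a path to a vertex outside the closure of the first side. After passing to a subsequence, the path first meets each wall at the same vertex $u$. The chords of $u$ then cut off decreasing arcs, all containing a fixed cusp in their interiors. Chords are locally finite, and a small horodisc at a cusp meets only the chords ending there. So only finitely many chords, and hence walls, occur. \qed

The walls through an edge $e$ are linearly ordered, like the integers, by inclusion of their sides. A pair of consecutive walls is a {\it sector} at $e$.

Take an abstract square for each wall together with a choice of side. We call the chosen side {\it near} and the other {\it far}. For each sector at $e$, glue along $e$ the two squares whose near sides face each other. The components of the resulting surface are the {\it blocks}. The edges of a block are sectors, and its squares are called its {\it faces}.

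There are two kinds of vertex in a block. Over $v$ there may be two faces with the same chord, giving a vertex of degree 2. Otherwise the faces run along successive sides of a tile of $v$, and the degree is at least 3, possibly infinite.

\head{Lemma 4.3.} {\sl For a block $X$ the following are equivalent: (i) $X$ has a vertex of degree 2; (ii) the near side of some face contains a common neighbour of two opposite vertices of that face; (iii) $X$ is formed by the faces of some $K(x,y)$ with $|N(x,y)|\ge3$.}

\head{Proof.} Clearly (iii) implies (i), and (i) implies (ii). Assume (ii), with opposite vertices $x,y$. Since the wall is not crossed, its far side is a face of $K(x,y)$. Consider two faces of $K(x,y)$ which share a path $x,z,y$. A wall lying between them would contain this path, and so would be crossed unless it were one of the two. Hence adjacent faces of $K(x,y)$ are glued to each other, which gives (iii). \qed

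We call these blocks {\it books}. Every edge of a book has an end of degree 2.

\head{Lemma 4.4.} {\sl The far sides of the faces of a finite block tile the sphere.}

\head{Proof.} Map each face homeomorphically onto the closure of its far side, respecting the edges. This is a local homeomorphism from a closed connected surface to the sphere, and so a homeomorphism. \qed

\section{Proofs of theorems III and I}

\head{Theorem III.} {\sl Suppose that a homogeneous cluster has a piecewise symmetry with at least one break. Then the cluster has walls, and every piecewise symmetry agrees on the four vertices of each wall with an element of $\Gamma_0$.}

\medskip
We begin with the Euler characteristic count. A component of the graph of breaks is a finite planar bipartite graph whose degrees are at least 3. Euler's formula shows that it has a quadrilateral face and a trivalent vertex. So walls exist and, by lemma 1.1, the vertices of one colour have small stabilisers.

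Name the colours $a$ and $b$ so that the stabilisers of $a$-vertices are small. If both colours have small stabilisers and one has triangular tiles, let $a$ be such a colour. The tiles of $a$-vertices are then $k$-gons, with $k=3$ or $4$.

Let $X$ be a block which is not a book. Each $a$-vertex of $X$ is a tile, whose rotation preserves $X$. Since $X$ is connected, these rotations act transitively on its faces and on its $b$-vertices. In particular the $b$-vertices have a common degree $s$, with $3\le s\le\infty$. By 1.3, all the chords of $X$ at $b$-vertices have the same $\lambda$.

By lemma 1.2, the edges of such blocks form at most two $\Gamma_0$-orbits. Passing to the next edge around the $b$-end commutes with $\Gamma_0$. So at each $b$-vertex of $X$, some element $\sigma\in\Gamma_0$ shifts the edges by two places.

\head{Lemma 5.1.} {\sl Suppose that a piecewise symmetry has exactly four breaks on a $b$-vertex, that they are consecutive edges of $X$, and that their jumps are equal. Then $s=4$.}

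\head{Proof.} Let the breaks be $x_1,\dots,x_4$, and let $x_5=\sigma x_3$ be the next edge. By lemma 1.1(iii), $\lambda(x_1,x_4)=\lambda(x_5,x_4)$. Applying $\sigma$ gives $\lambda(x_1,x_3)=\lambda(x_5,x_3)$. Since $x_1$ and $x_5$ lie on the same side of the chord $x_3x_4$, they coincide. \qed

Now let $f$ be any piecewise symmetry with a break. By lemma 4.2 there is a side $I$ of a wall $C$ which is minimal among the sides containing a break. Every other wall in $\bar I$ has exactly one side contained in $I$, which we call its {\it lower} side. Lower sides contain no breaks. A vertex in $I$ which carries a break is called {\it inner}. Let $Y$ be the graph formed by $C$ and the breaks in $I$.

If $v$ is inner, no chord of $v$ has breaks strictly on both sides. So the breaks of $v$ are vertices of a single tile $T(v)$. There are at least three of them, so the faces along $T(v)$ have lower far sides.

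Thus, at each break $e$ of $v$, the tile $T(v)$ determines a sector both of whose walls have lower far sides. We call it the {\it root} of $e$. There is at most one sector at $e$ with this property, since otherwise two lower sides would cover a dense subset of the sphere. So if both ends of $e$ are inner, they determine the same root. Both ends of the root are then tiles, and its block is not a book.

An inner vertex has at most two neighbours on $C$, so it is joined by a break to another inner vertex. In particular there are inner vertices of both colours. For an inner $a$-vertex $v$, the block $X(v)$ containing $T(v)$ is not a book. Let $Y_0$ be a component of $Y$ containing an inner vertex.

\head{Lemma 5.2.} {\sl Let $v$ be an inner $a$-vertex, and let $(v,x,v',y)$ be a $4$-cycle with $x,y$ vertices of $T(v)$. Then $xy$ is a side of $T(v)$. If $v'$ belongs to $Y$, the cycle is the face of $X(v)$ on that side.}

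\head{Proof.} Suppose that $xy$ is a diagonal of the square $T(v)$. Rotating the square gives a $4$-cycle which crosses the given one, so $v'$ is adjacent to all four vertices $x_1,\dots,x_4$ of $T(v)$. Let $(v,x_1,v'',x_2)$ be a face of $X(v)$. Since $v'$ is adjacent to $x_3$, it is not in the far side of this face. By lemma 4.3 it is not in the near side. So $v'=v''$. But then $x_3$ is a common neighbour of $v$ and $v''$ in the near side, contrary to lemma 4.3.

Now let $(v,x,v'',y)$ be the face on the side $xy$. Again $v'$ is not in its near side. If $v'$ belongs to $Y$, it is not in the far side, which is lower. So $v'=v''$. \qed

\head{Lemma 5.3.} {\sl We have $k=3$.}

\head{Proof.} Suppose that $k=4$. There are two cases.

\smallskip
{\it Case 1: the stabilisers of $b$-vertices are small.} Their tiles are then squares too. Let $X=X(v)$ for an inner $a$-vertex $v$. All its vertices have degree 4, so $X$ is the quotient of the square grid by a group of translations. This group is invariant under a quarter turn, so it is trivial or cocompact. A torus is excluded by lemma 4.4, so $X$ is the square grid.

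Consider the finite graph formed by those roots which are edges of $X$. A vertex of this graph lying over an inner vertex has degree at least 3. Let $u$ be any other vertex of it, so that $u$ lies over a vertex of $C$, and let $e$ be a root at $u$. Consider the face at $u$ which lies between the tile of $u$ and the complement of $I$. Its near side is contained in $I$. Its far side is not lower, so it is not one of the two faces at $e$. Hence its near side contains the break $e$, and by minimality equals $I$.

So all such vertices $u$ lie on one square. Since our graph has a vertex off that square, its convex hull with the square has an extreme point off the square. This is a vertex of degree at most 2, a contradiction.

\smallskip
{\it Case 2: they are not small.} By lemma 1.1, inner $b$-vertices have degree at least 4 in $Y$. An inner $a$-vertex either has degree 4, or has degree 3 and one {\it diagonal} corner, spanning a diagonal of its tile. Give the diagonal corners of $Y_0$ the angle $\pi$, and all other corners the angle $\pi/2$.

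Inner vertices then have non-positive curvature. If $Y_0$ contains $C$, the vertices of $C$ have total curvature less than $4\pi$, since one of them has degree at least 3. By Euler's formula some face has positive curvature, that is, at most three corners which are not diagonal. It is not a quadrilateral, by lemma 5.2. So it is a hexagon
$$Z=(a_1,b_3,a_2,b_1,a_3,b_2)$$
with diagonal corners at $a_1,a_2,a_3$. Let $\rho_i$ be a quarter turn of $T(a_i)$. We claim that $\rho_ib_i=b_i$.

The cycles $Z$ and $\rho_1Z$ cross at $a_1$, so they cross somewhere else. The vertices $\rho_1b_2$ and $\rho_1b_3$ are the other two vertices of $T(a_1)$. Comparing the values of $\lambda$ for sides and diagonals shows that they are not on $Z$, and that $\rho_1b_1\ne b_2,b_3$. So if $\rho_1b_1\ne b_1$, the cycles cross at another $a$-vertex, say $a_2$. Their corners there are the two diagonals of $T(a_2)$.

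We cannot have $\rho_1a_2=a_2$, for then $a_2$ would be adjacent to $b_2$ and $b_3$, contrary to lemma 5.2. Hence $\rho_1T(a_3)=T(a_2)$. The vertex $x=\rho_1b_2=\rho_1^{-1}b_3$ then belongs to all three tiles $T(a_i)$. By lemma 5.2, the three $4$-cycles $(a_i,x,a_j,b_l)$, with $\{i,j,l\}=\{1,2,3\}$, are faces of $X(a_1)$. They close up around $x$, so $s=3$. But $a_1$ has an inner neighbour whose tile is a vertex of this block and has at least four breaks. This proves the claim.

Now $\rho_1^2$ fixes $b_1$ and interchanges $b_2$ and $b_3$, and similarly for $\rho_2^2$ and $\rho_3^2$. These three half turns permute the $b_i$ faithfully, so they generate a dihedral group of order 6. Their axes meet at one point at angles $\pi/3$. The stabiliser of that point in $\Gamma$ is a finite group in which all three axes are fourfold. This is impossible, since distinct fourfold axes of a finite rotation group are perpendicular. \qed

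Every inner $a$-vertex now has exactly three breaks, at the vertices of a triangular tile. By lemmas 1.1(i) and 1.2, their jumps all have the same value $j_0$, which does not depend on the vertex. Moreover, the constant $j_0$ gives a relation on every triangular tile of an $a$-vertex.

\head{Lemma 5.4.} {\sl There is an inner $a$-vertex $v$ for which $X(v)$ has $s\le5$.}

\head{Proof.} If the stabilisers of $b$-vertices are small, then $s\le4$ by lemma 1.2. Otherwise inner $b$-vertices have degree at least 4 in $Y$. We assign angles to the corners of $Y_0$, in units of $\pi/3$. A corner at an $a$-vertex has angle 2. A corner at a $b$-vertex has angle 1 if its face is a quadrilateral, and 2 otherwise. Every face has non-positive curvature, so the curvatures of the vertices add up to at least 12. An inner $a$-vertex has curvature 0, and an inner $b$-vertex has curvature at most 2.

Call an inner $b$-vertex {\it special} if it is joined by a break to $C$. If $Y_0$ contains $C$, we claim that $C$ and the special vertices together contribute at most 10.

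An $a$-vertex of $C$ of degree $d$ has curvature $6-2d$ and $d-2$ special neighbours. So the two $a$-vertices of $C$ and the special vertices contribute at most 4. They contribute at most 2 if some special vertex is joined to both. A $b$-vertex of $C$ contributes at most 3, unless it has degree 2 and lies on two quadrilaterals. In that case it contributes 4, and some special vertex is joined to both $a$-vertices. The claim follows.

Hence some inner $b$-vertex which is not special has positive curvature. Either it has degree 5 and lies on five quadrilaterals, or it has degree 4 and lies on at least three. All its neighbours in $Y$ are inner, so all its jumps equal $j_0$. By lemma 5.2, the quadrilaterals are consecutive faces of one block. In the first case $s=5$. In the second case $s=4$, by lemma 5.1. \qed

Let $X$ be this block. Its $a$-vertices are triangles, which fit together $s$ at a time around its $b$-vertices. So $X$ is finite, and by lemma 4.4 the triangles form a tetrahedron, an octahedron or an icosahedron.

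The $4$-cycles in the graph of $X$ are its faces, so every wall lies in the closure of one of the far sides. Let $J$ be a far side whose closure contains $C$. Since $I$ contains a vertex of $X$, it is not contained in $J$. So $I$ contains the corresponding near side, and this near side contains a break. By minimality it equals $I$.

Thus $C$ is a face of $X$, and all the other faces have lower far sides. In particular, every break in $I$ is an edge of $X$.

\head{Lemma 5.5.} {\sl Every edge of $X$ not on $C$ is a break with jump $j_0$, and the constant $j_0$ gives a relation at every vertex of $X$.}

\head{Proof.} If $s=3$, the graph of $X$ is that of a cube, and the four vertices not on $C$ form a cycle. One break at any of them forces three, so all of them are inner. Their jumps equal $j_0$ by lemma 1.1(i).

Let $s=4$ or $5$. The two $a$-vertices of $C$ are adjacent triangles of the polyhedron. Call a $b$-vertex {\it free} if it is on neither of them. The free vertices span a connected subgraph of the polyhedron, and every other triangle has a free vertex.

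All jumps at a free vertex equal $j_0$. We claim that it has either $s$ breaks or none. Four breaks out of five are excluded by lemma 5.1. Three breaks would span an equilateral triangle, by lemma 1.1(i), and this triangle would use both a side and a diagonal of the tile. But the tile would then be regular: by $\sigma$ if $s=5$, and by lemmas 1.1(ii) and 1.2 if $s=4$. By Ptolemy's identity its sides and diagonals would have different $\lambda$. This proves the claim.

Starting from one inner triangle, we conclude that every triangle other than the two on $C$ is inner. So the constant $j_0$ gives a relation at the free vertices, and by symmetry at every $b$-vertex of $X$. Two edges remain, at the two $b$-vertices which are neither free nor on $C$. At each of these vertices all the other jumps equal $j_0$, so the last one does too.

In all cases the relation at the remaining vertices follows by symmetry. \qed

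\head{Proof of Theorem III.} We have seen that walls exist, and we use induction on the number of breaks of $f$. If there are none, $f$ is a single element of $\Gamma_0$. Otherwise let $I$, $C$ and $X$ be as above.

On the far side of each face $g\ne C$ of $X$, the map $f$ agrees with some $\gamma_g\in\Gamma_0$. Adjacent elements differ by the jump $j_0$. By lemma 5.5 we can extend this assignment to an element $\gamma_C\in\Gamma_0$, with jump $j_0$ across each edge of $C$. Then $\gamma_C$ agrees with $f$ on the four vertices of $C$.

Define $f'$ to be $\gamma_C$ in $I$ and $f$ elsewhere. This is a piecewise symmetry. We have removed at least eight breaks and created at most four, so the theorem holds for $f'$.

On a wall which does not meet $I$, the maps $f$ and $f'$ agree. Any other wall lies in the closed far side of a face $g\ne C$, and on its vertices $f$ agrees with $\gamma_g$. \qed

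\head{Proof of Theorem I.} Suppose that the theorem fails, and let $F$ be as in section 3. By proposition 3.3 and theorem II, $F$ has finitely many breaks, and away from them it agrees locally on $\Lambda$ with elements of $\Gamma$. There is at least one break, since $\Lambda$ is connected and $F$ is not injective on it. So the contact graph has an edge, and therefore a periodic edge.

Replace $F$ by an iterate which fixes this edge and its two discs. By proposition 3.2 the cluster of this edge is homogeneous, and the iterates of $F$ are piecewise symmetries of it. The map $F$ has a break in this cluster. Otherwise it would be injective on the cluster, contrary to proposition 3.2.

By theorem III, the cluster has a wall on which every iterate of $F$ is injective. By proposition 3.2, some iterate maps this wall onto a single edge. This contradiction proves the theorem. \qed

\begin{thebibliography}{99}
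\bibitem{BKM} M.~Bonk, B.~Kleiner and S.~Merenkov, Rigidity of Schottky sets, {\it Amer. J. Math.} {\bf 131} (2009), 409--443.
\bibitem{BLM} M.~Bonk, M.~Lyubich and S.~Merenkov, Quasisymmetries of Sierpi\'nski carpet Julia sets, {\it Adv. Math.} {\bf 301} (2016), 383--422.
\bibitem{KMS} L.~Keen, B.~Maskit and C.~Series, Geometric finiteness and uniqueness for Kleinian groups with circle packing limit sets, {\it J. Reine Angew. Math.} {\bf 436} (1993), 209--219.
\bibitem{LLM} R.~Lodge, Y.~Luo and S.~Mukherjee, Circle packings, kissing reflection groups and critically fixed anti-rational maps, {\it Forum Math. Sigma} {\bf 10} (2022).
\bibitem{LLMM} R.~Lodge, M.~Lyubich, S.~Merenkov and S.~Mukherjee, On dynamical gaskets generated by rational maps, Kleinian reflection groups, and Schwarz reflections, {\it Conform. Geom. Dyn.} {\bf 27} (2023).
\bibitem{LMM} Y.~Luo, M.~Mj and S.~Mukherjee, Universality of the Basilica, arXiv:2601.13553.
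\bibitem{LZ} Y.~Luo and Y.~Zhang, On quasiconformal non-equivalence of gasket Julia sets and limit sets, {\it Ergodic Theory Dynam. Systems} (2025).
\bibitem{Maskit} B.~Maskit, {\it Kleinian Groups}, Springer, 1988.
\bibitem{McM} C.~McMullen, Iteration on Teichm\"uller space, {\it Invent. Math.} {\bf 99} (1990), 425--454.
\bibitem{Mer} S.~Merenkov, On locally distinguishing Sierpi\'nski dynamical systems, arXiv:2606.18505.
\bibitem{Pen} R.~Penner, The decorated Teichm\"uller space of punctured surfaces, {\it Comm. Math. Phys.} {\bf 113} (1987), 299--339.
\bibitem{Rick} S.~Rickman, Removability theorems for quasiconformal mappings, {\it Ann. Acad. Sci. Fenn. Ser. A I} {\bf 449} (1969).
\bibitem{Sul} D.~Sullivan, Quasiconformal homeomorphisms and dynamics I, {\it Ann. of Math.} {\bf 122} (1985), 401--418.
\end{thebibliography}
\end{document}
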